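# Berger-type theorems for the normal holonomy of real submanifolds of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the generic local structure of an arbitrary submanifold of a sphere whose normal holonomy is irreducible and non-transitive: it is swept out by Möbius images of one orbit of an s-representation. No homogeneity, minimality, completeness or complex structure is assumed. The same method, extended to reducible holonomy, proves Olmos' 1994 conjecture on the normal holonomy of homogeneous submanifolds.

## 1. Introduction

Let $M^n\subset S^N\subset\mathbb R^{N+1}$ be a connected submanifold. *Normal holonomy* means the restricted holonomy group of the normal bundle $\nu$ of $M$ in the sphere. It is *transitive* if it is transitive on the unit sphere of a normal space. *Full* and *irreducible*, applied to $M$, refer to $\mathbb R^{N+1}$. An *s-representation* is the isotropy representation of a semisimple Riemannian symmetric space.

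The extrinsic analogue of Berger's problem asks which submanifolds have non-transitive normal holonomy.

### Previous results

* **Constant principal curvatures.** This case is settled by Heintze–Olmos–Thorbergsson [HOT] and Thorbergsson [Th].
* **Complex submanifolds.** Console and Di Scala [CD] computed the normal holonomy of the parallel submanifolds of $\mathbb CP^N$. Their conjecture was proved by Console, Di Scala and Olmos [CDO]. Di Scala and Vittone [DV] treated the non-complete case.
* **Homogeneous submanifolds.** Olmos [O2] conjectured Theorem B below and proved it when the normal holonomy fixes a nonzero vector. It is also known:
  * for $n=2$ [BCO] and $n=3$ (Olmos–Riaño-Riaño [OR1]);
  * for irreducible holonomy in the maximal codimension $\frac12n(n+1)-1$ [OR1];
  * when some irreducible holonomy factor is non-transitive and its traceless shape operators satisfy a rationality condition [OR2].
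* **Other real submanifolds.** The maximal codimension result holds with minimality in place of homogeneity [OR1]. The rank theorems of [DO] and the recent [CLO] require parallel normal fields and curvature normals of constant length.

To my knowledge, no structure theorem was known for general real submanifolds, and Olmos' conjecture was open in general for $n\ge4$.

### New results

View $S^N$ as the projectivized light cone of Minkowski space $\mathbb L^{N+2}$. Let $K$ act on $U$ as an irreducible s-representation of rank at least 3. Let $O$ be an orbit in the unit sphere whose connected slice representation, on the normal space in the sphere, is irreducible. Let $\Sigma$ be a manifold of dimension $N+1-\dim U\ge0$, and let
$$\iota_b:\mathbb Re_0\oplus U\to\mathbb L^{N+2},\qquad b\in\Sigma,\quad \langle e_0,e_0\rangle=-1,$$
be a smooth family of linear isometric embeddings. Assume that the 1-form $\iota^*d\iota$ takes values in $\mathfrak k$, where $\iota^*$ is the adjoint. Wherever the map
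$$\Sigma\times O\to S^N,\qquad (b,x)\mapsto[\iota_b(e_0+x)]$$
is an immersion, we call it an **orbit bundle**.

If $\Sigma$ is a point, this is a Möbius image of $O$. Any submanifold $\Sigma$ of hyperbolic space $H^{N+1}$ with flat normal bundle of rank $\dim U$ gives an example: take $\iota e_0$ to be the position vector and $\iota|_U$ a parallel normal frame.

**Theorem A.** *Let $M\subset S^N$ have irreducible, non-transitive normal holonomy. Then every point of an open dense subset of $\{R^\perp\neq0\}$ has a neighbourhood that is an open part of an orbit bundle. Conversely, the normal holonomy of a connected open part of an orbit bundle is the connected slice representation of $O$, which is irreducible and non-transitive.*

**Theorem B (Olmos' conjecture).** *Let $M^n\subset S^N$, $n\ge2$, be a full irreducible orbit of a compact connected group $G\subset SO(N+1)$. If its normal holonomy is not transitive, then $M$ is an orbit of an s-representation.*

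### Method

The starting point is the idea of [CD]. Since the normal holonomy is an s-representation, it is its own connected normalizer, so isometries act through parallel transport. Its representation theory then constrains the second fundamental form. That paper treats only complex submanifolds, and mentions Olmos' conjecture only as an analogy.

The main new ingredient is Proposition 3, a pointwise substitute for the isotropy group. It shows that a holonomy factor of higher rank preserves the spectrum of the shape operators up to umbilical terms. The use of a longest curvature normal in Section 5 is adapted from [O2] and [DO]. The light-cone lift in Section 6 is standard in Möbius geometry.

## 2. Background

We use the following published results.

**(F1)** [O1] The normal space splits as $V_0\oplus V_1\oplus\dots\oplus V_m$ and the normal holonomy as $\Phi=\Phi_1\times\dots\times\Phi_m$. Each $\Phi_s$ acts on $V_s$ as an irreducible s-representation, and trivially on the other summands.

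**(F2)** The connected group of an s-representation is the identity component of its normalizer in the orthogonal group [BCO]. If it is irreducible of rank at least 2, every strictly larger compact connected orthogonal group is transitive on the sphere [Si].

**(F3)** [O2] Theorem B holds if $V_0\neq0$.

**(F4)** A connected isoparametric submanifold of Euclidean space is an open part of a complete one [Te]. If it is full, irreducible and of codimension at least 3, that extension is a principal orbit of an irreducible s-representation [Th]. Its parallel focal manifolds are then orbits too. The principal holonomy tubes of a submanifold with constant principal curvatures are isoparametric [HOT].

**(F5)** [HO] The normal holonomy of a full orbit of an s-representation is its connected slice representation.

From now on $V=V_1\oplus\dots\oplus V_m$ has no trivial summand. Fix a Cartan subspace $\mathfrak a=\bigoplus\mathfrak a_s$, with orthogonal projection $\pi:V\to\mathfrak a$ and Weyl group $W$. Non-transitivity means $\dim\mathfrak a\ge2$.

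We regard roots as vectors in $\mathfrak a$. The root space decompositions are
$$V=\mathfrak a\oplus\bigoplus_{\alpha>0}V_\alpha,\qquad \mathfrak f:=\operatorname{Lie}\Phi=\mathfrak m\oplus\bigoplus_{\alpha>0}\mathfrak f_\alpha .$$
Here $\mathfrak m$ kills $\mathfrak a$. For $x\in\mathfrak f_\alpha$ and $H\in\mathfrak a$ we have $xH=\langle\alpha,H\rangle\hat x$, where $x\mapsto\hat x$ is an isomorphism $\mathfrak f_\alpha\to V_\alpha$. We write $V_{[\alpha]}$ and $\mathfrak f_{[\alpha]}$ for the sums over the roots proportional to $\alpha$.

**Lemma 1.** *Let $\omega,c\in\Lambda^2\mathfrak a$ and $a_i,b_i\in\mathfrak a$. If $\sigma\omega+\sum a_i\wedge\sigma b_i+c=0$ for all $\sigma\in W$, then $\omega=0$ and $\sum a_i\wedge\sigma b_i=0$ for all $\sigma$.*

*Proof.* The exterior powers of an irreducible reflection representation are irreducible and pairwise inequivalent (Steinberg; [Bo, Ch. V, §2, Ex. 3]). Also
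$$\Lambda^2\mathfrak a=\bigoplus_s\Lambda^2\mathfrak a_s\oplus\bigoplus_{s<t}\mathfrak a_s\otimes\mathfrak a_t .$$
So no two of the $W$-modules $\Lambda^2\mathfrak a$, $\mathfrak a$, $\mathbb R$ have a common constituent. Their spaces of matrix coefficients are therefore independent. ∎

**Lemma 2.** *Let $w=\sum w_s\in V$. On any nonempty open subset of $\Phi$, the differences of the values of $k\mapsto\pi(k^{-1}w)$ span $\bigoplus_{w_s\ne0}\mathfrak a_s$.*

*Proof.* Suppose $\langle w,kH\rangle$ is constant on an open set. By analyticity it is constant on $\Phi$, so it equals its mean value $0$. Hence $H$ is orthogonal to $\operatorname{span}\Phi w=\bigoplus_{w_s\neq0}V_s$. ∎

## 3. Algebraic rigidity

**Proposition 3.** *Let $V$ be irreducible of rank at least 2, and let $T$ be a Euclidean space of dimension $d$. Let $A:V\to\operatorname{Sym}(T)$ be linear. Suppose that $A(k\mathfrak a)$ is commutative for every $k\in\Phi$, and that $T$ is irreducible under $A(V)$. Then there are $w\in V$ and a $W$-invariant multiset $\{\mu_1,\dots,\mu_d\}\subset\mathfrak a$ such that*
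$$\det(t-A_{kH})=\prod_i\big(t-\langle\mu_i,H\rangle-\langle w,kH\rangle\big)\qquad(k\in\Phi,\ H\in\mathfrak a).\tag{1}$$
*In particular $\langle w,\xi\rangle=\frac1d\operatorname{tr}A_\xi$.*

*Proof.* Choose a connected open subset of $\Phi$ on which the common eigenspaces $E_i(k)$ of $A(k\mathfrak a)$ are smooth. Write $A_{kH}=\langle\lambda_i(k),H\rangle$ on $E_i(k)$. Fix $i$, and define $F(k)\in V$ by letting $\langle F(k),\xi\rangle$ be the normalized trace of the compression of $A_\xi$ to $E_i(k)$.

Let $H$ be regular and separate the $\lambda_j(k)$. Near $\xi=kH$, the eigenvalue $\psi(kH)=\langle\lambda_i(k),H\rangle$ of $A_\xi$ has constant multiplicity. So it is a smooth function of $\xi$, and its gradient is $F(k)$ by first-order perturbation theory.

Let $\partial_x$ be the left-invariant derivative along $x\in\mathfrak f$, and put $\omega(x)=k^{-1}\partial_xF$. The Hessian of $\psi$ kills $k\mathfrak a$ and maps $kxH$ to $k\omega(x)$. Its symmetry gives
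$$\omega(x)\perp\mathfrak a,\qquad \langle\omega(x),yH\rangle=\langle\omega(y),xH\rangle .$$
The second identity is linear in $H$, so it holds for all $H\in\mathfrak a$. It follows that $\omega(\mathfrak m)=0$ and $\omega(\mathfrak f_{[\alpha]})\subset V_{[\alpha]}$.

From $[\partial_x,\partial_y]=\partial_{[x,y]}$ we get
$$\partial_x\omega(y)-\partial_y\omega(x)=\omega([x,y])-x\,\omega(y)+y\,\omega(x).\tag{2}$$
Take $x\in\mathfrak f_{[\alpha]}$ and $y\in\mathfrak f_{[\beta]}$ with $\alpha,\beta$ not proportional. The two terms on the left lie in $V_{[\beta]}$ and $V_{[\alpha]}$. The right side involves only roots proportional to neither. Hence $\partial_x\omega(y)=0$.

The spaces $\mathfrak f_\alpha$ with $\alpha\notin\mathbb R\beta$ generate $\mathfrak f$. Indeed, their sum is stable under $\mathfrak m+\mathfrak f_{[\beta]}$, so they generate an ideal. The complementary ideal lies in $\mathfrak m+\mathfrak f_{[\beta]}$, so it kills $\mathfrak a\cap\beta^\perp\ne0$. Its fixed space is $\Phi$-invariant, hence all of $V$, and so this ideal is zero.

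Therefore $\omega$ is independent of $k$, and by (2) it is a cocycle. The Casimir operator is invertible on $V$, so $H^1(\mathfrak f,V)=0$. Thus $\omega(x)=x\mu_i$ for some $\mu_i\in V$. Since $\omega(x)\perp\mathfrak a$, we have $\mu_i\perp\mathfrak f\mathfrak a$, that is, $\mu_i\in\mathfrak a$. Integrating gives $F(k)=k\mu_i+w_i$ with $w_i$ constant, so
$$\lambda_i(k)=\mu_i+\pi(k^{-1}w_i).$$

If $y\in V_\alpha$ and $H\in\mathfrak a\cap\alpha^\perp$, then $y$ and $H$ lie in a common Cartan subspace, so $[A_{ky},A_{kH}]=0$. Hence $\langle A_{ky}E_i,E_j\rangle\ne0$ forces $\lambda_i-\lambda_j\in\mathbb R\alpha$. For generic $k$, Lemma 2 shows that this forces $w_i=w_j$. Since $T$ is irreducible, all the $w_i$ are equal to a single $w$.

This proves (1) on an open set, and hence everywhere by analyticity. Replacing $(k,H)$ by $(k\sigma,\sigma^{-1}H)$ shows that the multiset is $W$-invariant. In particular $\sum\mu_i=0$. ∎

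## 4. Weights and blocks

Pass to the universal cover of $M$. Let $P$ be the holonomy bundle, a principal $\Phi$-bundle of isometries $u:V\to\nu_p$. The subbundles $\nu_s=u(V_s)$ are parallel. Let $h$ be the second fundamental form and $A$ the shape operator.

The tensor $R^\perp$ takes values in the holonomy algebra. By the Ricci equation, $[A_\xi,A_\eta]=0$ if $\xi,\eta\in u(\mathfrak a)$, and also if $\xi\in\nu_s$ and $\eta\in\nu_t$ with $s\ne t$.

### Weights

A *weight* at $u$ is a vector $\lambda\in\mathfrak a$ such that
$$E_\lambda=\{X: A_{uH}X=\langle\lambda,H\rangle X\text{ for all }H\in\mathfrak a\}\neq0 .$$
On an open dense set $P^\circ\subset P$, the distinct weights $\lambda_i$ and the spaces $E_i$ are locally smooth. We pull $TM$ and its connection back to $P$. Derivatives along tangent vectors of $M$ always mean derivatives along horizontal lifts.

For sections $Y$ of $E_j$ and $Z$ of $E_l$,
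$$\pi u^{-1}(\nabla_Xh)(Y,Z)=\langle Y,Z\rangle X\lambda_j+\langle\nabla_XY,Z\rangle(\lambda_j-\lambda_l).$$
The Codazzi equation therefore gives the following.

**(C1)** If $X,X'\in E_i$ and $Y\in E_j$ with $j\neq i$, then $\langle X,X'\rangle\,Y\lambda_i=\langle\nabla_XX',Y\rangle(\lambda_i-\lambda_j)$.

**(C2)** If $\lambda_i,\lambda_j,\lambda_l$ are not collinear, then $\langle\nabla_{E_i}E_j,E_l\rangle=0$.

### Blocks

For each $s$, decompose $T_pM$ into isotypic components under the algebra generated by $A(\nu_s)$. A *block* is a nonzero intersection of such components, one for each $s$. The blocks are invariant under all shape operators, and $T_pM$ is their orthogonal sum.

Let $\Lambda_s(u)$ be the set of $\mathfrak a_s$-weights of a block $B$. It depends only on $u|_{V_s}$. Every nonzero $A(\nu_s)$-invariant subspace of $B$ has the same $\mathfrak a_s$-weights as $B$. Hence the set of weights of $B$ is $\Lambda_1\times\dots\times\Lambda_m$.

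If $\dim\mathfrak a_s\ge2$, Proposition 3 gives
$$\Lambda_s(u)=\{\mu_i(p)+\pi(u^{-1}w(p))\},\qquad w(p)\in\nu_s .\tag{3}$$
All the $\mu_i$ vanish exactly when $A(\nu_s)$ acts on $B$ by scalars.

**Lemma 4.** *Suppose that $B$, $w$ and some nowhere zero $\mu=\mu_i$ in (3) are smooth on an open subset of $M$. Put $\theta=d\log|\mu|$. Then*
$$d\mu=\theta\,\mu,\qquad \langle\nabla^\perp_Yw,\xi\rangle=-\theta\big(A_\xi Y-\langle w,\xi\rangle Y\big)\quad(\xi\in\nu_s).\tag{4}$$

*Proof.* Work at a generic $u$, and let $Y\in E_j$. Put $\mu'=Y\mu$ and $v=\pi(u^{-1}\nabla_Y^\perp w)$. Let $z$ be the $\mathfrak a_s$-component of $\lambda_j-\pi(u^{-1}w)$. Projecting (C1) to $\mathfrak a_s$ gives
$$(\sigma\mu'+v)\wedge(\sigma\mu-z)=0\qquad(\sigma\in W).$$
By Lemma 1, $\mu'=c\mu$ for some $c$, and $(cz+v)\wedge\sigma\mu=0$ for all $\sigma$. The vectors $\sigma\mu$ span $\mathfrak a_s$, which has dimension at least 2. So $v=-cz$, with $c=\theta(Y)$. This is (4) for $Y\in E_j$ and $\xi\in u(\mathfrak a_s)$. Linearity and continuity give the general case. ∎

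**Lemma 5.** *On an open subset of $P^\circ$, let $\lambda\ne\mu$ be weights with $\mu$ constant. Assume that no third weight lies on the line through them, and that $E_\lambda,E_\mu$ lie in mutually orthogonal shape-invariant subspaces. Define $\zeta\in E_\mu$ by $Y\lambda=\langle\zeta,Y\rangle(\lambda-\mu)$ for $Y\in E_\mu$. Then for unit $Y\in E_\mu$,*
$$\langle\nabla_Y\zeta,Y\rangle=\langle\zeta,Y\rangle^2+1+\langle\lambda,\mu\rangle.\tag{5}$$

*Proof.* Take unit sections $X$ of $E_\lambda$ and $Y$ of $E_\mu$. By (C1) and (C2), $E_\mu$ is autoparallel, and
$$\nabla_YX\in E_\lambda,\qquad \nabla_XY\equiv-\langle\zeta,Y\rangle X \pmod{E_\mu}.$$
Since $R^\perp(X,Y)=0$, the bracket of the horizontal lifts of $X$ and $Y$ is horizontal. Expanding the curvature tensor therefore gives
$$\langle R(X,Y)Y,X\rangle=-\langle\zeta,\nabla_YY\rangle+Y\langle\zeta,Y\rangle-\langle\zeta,Y\rangle^2 .$$
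Differentiating $\langle A_{uH}Y,Y\rangle=\langle\mu,H\rangle$ along the fibre shows that $h(Y,Y)=u\mu$. Also $h(X,Y)=0$. So by the Gauss equation the left side equals $1+\langle\lambda,\mu\rangle$. ∎

## 5. Proof of Theorem B

By (F3) we may assume $V_0=0$. Since $M$ is analytic, it then has **no nonzero local parallel normal field**.

Replace $M$ and $G$ by their universal covers. The group $G$ maps holonomy bundles to holonomy bundles, which defines a continuous homomorphism $G\to N_{O(V)}(\Phi)/\Phi$. By (F2) the target is discrete, so $G$ preserves $P$. This is the normalizer argument used in [CD].

Thus $G\times\Phi$ is transitive on $P$, and the weights are $G$-invariant. The isotropy groups of $G$ on $M$ are connected, so the blocks form $G$-invariant distributions.

Call a block $B$

* *constant* if its weights are constant on $P$;
* *pure of type $s$* if $\dim\mathfrak a_s=1$ and $A(\nu_t)B=0$ for all $t\neq s$;
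* *wild* if $A_\xi|_B=\langle w,\xi\rangle\mathrm{Id}$ for all $\xi$, where the normal field $w\ne0$ lies in no $\nu_s$ with $\dim \mathfrak a_s=1$.

A block may be both constant and pure.

### Step 1. Every block is constant, pure or wild

If all shape operators are scalar on $B$, this is clear. So suppose that $A(\nu_s)$ is not scalar on $B$.

We claim that $\Lambda_t$ is constant for every $t\ne s$. For $\xi\in\nu_s$, let $q(\xi)$ be the squared norm of the traceless part of $A_\xi|_B$. This is a quadratic form on $\nu_s$. By homogeneity, $\operatorname{tr}q$ is a positive constant.

Put $\mathfrak a'=\bigoplus_{t\ne s}\mathfrak a_t$, and write the weights of $B$ as $(\lambda,\lambda')\in\mathfrak a_s\oplus\mathfrak a'$. Work at a generic $u$, where $|\Lambda_s|\ge2$. Fix $\lambda'$, and let $Y$ be any weight vector, of weight $(\kappa,\kappa')$.

* If $\lambda'=\kappa'$, apply (C1) with some $\lambda\neq\kappa$. This gives $Y\lambda'=0$.
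* If $\lambda'\ne\kappa'$, (C1) gives $Y(\lambda,\lambda')=c\,(\lambda-\kappa,\lambda'-\kappa')$. The second component shows that $c$ does not depend on $\lambda\in\Lambda_s$. So every difference $\delta$ of elements of $\Lambda_s$ satisfies $Y\delta=c\delta$. Hence $(\nabla_Yq)(\xi)=2c\,q(\xi)$ for $\xi\in u(\mathfrak a_s)$.

In both cases, for $H\in\mathfrak a'$ and $\xi\in u(\mathfrak a_s)$,
$$2q(\xi)\langle Y\lambda',H\rangle=(\nabla_{Y'}q)(\xi),\qquad Y':=\langle\lambda',H\rangle Y-A_{uH}Y .$$
By linearity this holds for all $Y\in T_pM$. Neither $Y\lambda'$ nor $Y'$ changes when $u$ is moved by $\Phi_s$. So the identity holds for an open set of $\xi\in\nu_s$, and hence for all $\xi\in\nu_s$. Taking the trace over $\xi$ gives $Y\lambda'=0$.

Thus for $H\in\mathfrak a'$, the characteristic polynomial of $A_{uH}|_B$ is constant along horizontal curves. Any two points of $P$ are joined by such a curve, and the claim follows.

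There are now three cases.

1. If $A(\nu_t)$ is non-scalar on $B$ for a second index $t$, the claim applied to both indices shows that $B$ is constant.
2. If $\dim\mathfrak a_s\ge2$, the $\mu_i$ in (3) are constant by homogeneity. By Lemma 4, $w$ is parallel, so $w=0$ and $B$ is constant.
3. Otherwise $\dim\mathfrak a_s=1$, and for each $t\neq s$ the set $\Lambda_t=\{\pi(u^{-1}w_t)\}$ is constant. By Lemma 2, $w_t=0$, so $B$ is pure.

### Step 2. There are no wild blocks

Suppose there are, and choose a wild block $E$ whose normal $w$ has maximal length. Its weight is $\lambda=\pi(u^{-1}w)$. By Lemma 2,

$(*)$ on no open subset of a fibre of $P$ does $\lambda$ stay in an affine line.

Using Lemma 2 again for the other wild blocks, we see that $E_\lambda=E$ on $P^\circ$. By (C1) there is a $G$-invariant vector field $Z\perp E$ such that, for $X,X'\in E$ and $Y\perp E$,
$$\langle\nabla_XX',Y\rangle=\langle X,X'\rangle\langle Z,Y\rangle,\qquad \nabla^\perp_Yw=\langle Z,Y\rangle w-h(Z,Y).\tag{6}$$

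**(a) $Z$ lies in the sum $C$ of the constant blocks.**

Since $G$ preserves $P$ and $w$, the function $u^{-1}w$ takes values in a single $\Phi$-orbit. Choose $u_0$ with $\mu:=u_0^{-1}w\in\mathfrak a$. The orbit is orthogonal to $\mathfrak a$ at $\mu$, so $\nabla^\perp w\perp u_0(\mathfrak a)$. By (6), $Z\in E_\mu(u_0)$.

Hence every block in which $Z$ has a nonzero component has $\mu$ as a weight at $u_0$. Such a block is not pure, because $\mu$ lies in no one-dimensional $\mathfrak a_s$. It is not wild either: its normal $w'\ne w$ would satisfy $\pi(u_0^{-1}w')=u_0^{-1}w$, giving $|w'|>|w|$.

**(b) $Z=0$.**

Otherwise $\mu$ is a constant weight, and $E_\mu\subset C$ on $P^\circ$. We check that no third weight $\lambda'$ is collinear with $\lambda$ and $\mu$ on an open set.

* A constant $\lambda'$ would contradict $(*)$.
* Let $\lambda'$ belong to a pure block of type $s$. Choose $t\ne s$ with $w_t\ne0$. Moving $u$ by $\Phi_t$ fixes $\mu$ and $\lambda'$, and moves $\lambda$ in directions spanning $\mathfrak a_t$. So the line is $\mu+\mathfrak a_t$, contradicting $(*)$.
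* Let $\lambda'=\pi(u^{-1}w')$ belong to another wild block. By analyticity, $\lambda'\wedge\lambda+\mu\wedge(\lambda'-\lambda)=0$ on a whole fibre. Applying $W$ and Lemma 1 gives $\lambda'-\lambda\in\mathbb R\mu$ on that fibre. By Lemma 2, $\mathbb R\mu$ is one of the $\mathfrak a_s$, which is false.

So Lemma 5 applies on a dense open set, with $\zeta$ the $E_\mu$-component of $Z$. Since $E_\mu$ is autoparallel, it gives
$$\langle\nabla_YZ,Y\rangle=\langle Z,Y\rangle^2+1+\langle\lambda,\mu\rangle$$
for unit $Y\in C\cap E_\mu$. The spaces $C\cap E_\mu$ form a smooth bundle over all of $P$, so this identity also holds at $u_0$. There take $Y=Z/|Z|$. As $|Z|$ is constant, we obtain $0=|Z|^2+1+|\mu|^2$, a contradiction.

**(c) Conclusion.**

By (6), $w$ is now parallel along $E^\perp$. If $\dim E\ge2$, the Codazzi equation makes $w$ parallel along $E$ as well, which is impossible. So $E$ is locally spanned by a unit field $X$, and $\nabla^\perp_Xw\neq0$. For $Y,Y'\perp X$,
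$$R^\perp(Y,Y')w=-\langle[Y,Y'],X\rangle\nabla^\perp_Xw .$$

We show that the tensor $\langle[Y,Y'],X\rangle$ vanishes. If $Y,Y'$ lie in different blocks, or in one wild block, this follows from $R^\perp(Y,Y')=0$. Otherwise we may take $Y,Y'$ to be weight vectors of one constant or pure block. For equal weights, use the symmetry in (C1). For distinct weights, the line through them is fixed, so $(*)$ and (C2) apply on a dense set.

Hence $E^\perp$ is integrable. Restrict $w$ to one leaf, and extend it by parallel transport along the integral curves of $X$. Since $X$ is a common eigenvector of all shape operators, $R^\perp(X,\cdot)=0$. The extension is therefore a nonzero local parallel normal field, a contradiction.

### Step 3. Not all blocks are pure

Suppose they all are, and fix $s$ with $\dim\mathfrak a_s=1$. Since $\dim\mathfrak a\ge2$, we have $\nu_s^\perp\ne0$.

Let $D'$ and $D''$ be the common kernels of $A(\nu_s)$ and $A(\nu_s^\perp)$. Both are autoparallel, by the Codazzi equation for the two parallel subbundles. Put $T'=D'^\perp$ and $T''=D''^\perp$. These are nonzero because neither subbundle is flat. Purity gives $T'\subset D''$ and $T''\subset D'$.

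Let $X\in T'$ and $Y\in T''$ be unit fields. Since $D''$ is autoparallel, $\nabla_{T'}T''\subset T''$. Likewise $\nabla_{T''}T'\subset T'$. Together with the Gauss equation this gives
$$1=\langle R(X,Y)Y,X\rangle=-\langle\nabla_YY,\nabla_XX\rangle .$$
Sum over an orthonormal frame $X_a$ of $T'$. Since $\nabla_YY\in D'$, the $D'$-component $J$ of $\sum\nabla_{X_a}X_a$ is nonzero.

The field $J$ is $G$-invariant, hence complete and of constant length. Its flow $\varphi_t$ preserves $D'$. It acts on $TM/D'$ with Jacobian $e^{-t|J|^2}$, because $\sum\langle\nabla_{X_a}J,X_a\rangle=-|J|^2$.

On the other hand, $\varphi_t$ commutes with $G$, so it preserves every Killing field induced by $G$. These fields span $T_pM$, and they have bounded length because they are restrictions of linear fields to the sphere. So $d_p\varphi_t$ is bounded for $t\in\mathbb R$. This is a contradiction.

### Step 4. All weights are constant

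Otherwise some weight $\lambda$ has $d\lambda\ne0$ on an open subset of $P^\circ$. By Steps 1 and 2, it belongs only to pure blocks of one type $s$. It takes values in the line $\mathfrak a_s$. It is locally invariant under $G$ and under $\Phi_t$ for $t\ne s$, so it has nonzero derivative along $\Phi_s$.

By Step 3 there is a constant weight $\mu\notin\mathfrak a_s$. The line through $\mu$ and $\lambda$ meets $\mathfrak a_s$ only at $\lambda$. So a third weight lying on this line over an open set would be constant, or pure of a type $t\neq s$. The line would then be fixed under $\Phi_s$, and so would $\lambda$, which is false.

Hence Lemma 5 applies on a smaller open set. For $Y\in E_\mu$ we have $Y\lambda\in\mathfrak a_s\cap\mathbb R(\lambda-\mu)=0$, so $\zeta=0$. Then (5) gives $\langle\lambda,\mu\rangle=-1$. Since $\dim\mathfrak a_s=1$, this makes $\lambda$ constant, a contradiction.

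Thus $M$ has constant principal curvatures. By (F4), it is a focal manifold of an isoparametric holonomy tube of Euclidean codimension $\dim\mathfrak a+1\ge3$. The tube is full and irreducible, since otherwise $M$ would have a nonzero parallel normal field in the sphere. By (F4) again, $M$ is an orbit of an s-representation. ∎

## 6. Proof of Theorem A

In this section $V$ is irreducible of rank $r\ge2$. We first prove a criterion for constant principal curvatures.

**Lemma 6.** *Let $L$ be a connected submanifold of a space form of curvature $\varepsilon$, whose normal connection reduces to a $\Phi$-bundle $P$. Assume:*

1. *each weight has the form $g_i(p)m_i$, where $g_i$ is a smooth function on $L$ and $m_i\in\mathfrak a$ is fixed;*
2. *some weight $\mu\ne0$ is constant, and all weights are constant along $E_\mu$.*

*Then $\varepsilon>0$ and all weights are constant. Moreover, $L$ is locally an open part of an orbit of an irreducible s-representation of rank $r+1$, with irreducible slice representation.*

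*Proof.* We first work where the multiplicities are locally constant. Realize the space form as a Euclidean space if $\varepsilon=0$, and otherwise as a quadric $\langle p,p\rangle=1/\varepsilon$ in a flat space.

*The tube.* For small regular $H_0\in\mathfrak a$, the tube $\mathcal T=\{p+uH_0:u\in P\}$ has flat normal bundle. Its parallel normal fields are spanned by the $uH$ and, if $\varepsilon\ne0$, by $p$.

Let $\tilde{\mathfrak a}=\mathfrak a\oplus\mathbb Re$, with $e\perp\mathfrak a$ and $\langle e,e\rangle=\varepsilon$. Map it to the normal space by $H\mapsto uH$ and $e\mapsto-\varepsilon p$. Put $\ell(H+te)=t-\langle H,H_0\rangle$. The map preserves inner products and is injective on $\{\ell=1\}$.

Let $\mathcal R_p$ be the finite set of lines $\mathbb R\alpha$ and $\mathbb R(\lambda+e)$, where $\alpha$ is a root and $\lambda$ is a weight over $p$. By the tube formula, the curvature normals $\eta_i$ of $\mathcal T$ are the images of the points where these lines meet $\{\ell=1\}$.

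*A reflection symmetry.* Put $v=\mu+e$. We claim that $\langle v,v\rangle\neq0$ and that the reflection $s_v$ preserves $\mathcal R_p$.

The curvature normal $\eta$ corresponding to $v$ is parallel, so its eigendistribution $E$ is autoparallel. Put $\kappa=\langle\eta,\eta\rangle$. Along a unit speed geodesic $\gamma$ in a leaf of $E$, define $CX=-(\nabla_XY)^{E^\perp}$ for $X\in E^\perp$, where $Y\in E$ extends $\gamma'$.

For a parallel normal field $\zeta$ of $\mathcal T$, put $B_\zeta=(A_\zeta-\langle\eta,\zeta\rangle)|_{E^\perp}$. The Codazzi and Gauss equations give
$$B_\zeta'=B_\zeta C,\qquad C'=C^2+A_\eta .$$
For generic $\zeta$, let $Q=B_\zeta^{-1}$. Then $Q'=-CQ$, $\;Q''=-A_\eta Q$, and $B_\eta Q$ is constant. Hence $Q'''=-\kappa Q'$.

By hypothesis 2, the eigenvalues $1/\langle\eta_i-\eta,\zeta\rangle$ of $Q$ are constant along $\gamma$. Let $d_i$ be their multiplicities. Then $\operatorname{tr}Q''=0$ reads
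$$\sum_{\eta_i\ne\eta}d_i\frac{\langle\eta_i,\eta\rangle}{\langle\eta_i-\eta,\zeta\rangle}=0 .$$
Suppose $\kappa=0$, and let $\zeta\to\eta$. Each term with $\langle\eta_i,\eta\rangle\ne0$ tends to $d_i>0$. Such terms exist, because some root is not orthogonal to $\mu$. This contradiction shows that $\kappa\ne0$.

In a parallel frame we now have
$$Q(t)=Q(0)+\frac{\sin(\sqrt\kappa\, t)}{\sqrt\kappa}Q'(0)-\frac{1-\cos(\sqrt\kappa\, t)}{\kappa}A_\eta(0)Q(0).$$
The characteristic polynomial of the right side is constant for small real $t$, hence for all complex $t$. Choose $t$ with $\cos(\sqrt\kappa\,t)=-1$, and put $c_i=2\langle\eta_i,\eta\rangle/\kappa$. Then the numbers $(1-c_i)/\langle\eta_i-\eta,\zeta\rangle$ are again the eigenvalues of $Q(0)$.

This holds for all generic $\zeta$. So $c_i\ne1$, and $(\eta_i-c_i\eta)/(1-c_i)$ is a curvature normal. This proves the claim.

*The sign of $\varepsilon$.* The group generated by $s_v$ and $W$ consists of isometries, and it permutes a finite spanning set of non-null lines. It is therefore finite, and it preserves a positive definite form $(\cdot,\cdot)$.

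For $y$ a root or $y=v$, invariance under $s_y$ gives $(\cdot,y)=c_y\langle\cdot,y\rangle$. By symmetry, $c_y=c_{y'}$ whenever $\langle y,y'\rangle\ne0$. The root system is irreducible and $v$ is not orthogonal to all roots, so all the $c_y$ are equal. They are positive because the roots are spacelike. Hence $\langle\cdot,\cdot\rangle$ is positive definite on $\tilde{\mathfrak a}$, that is, $\varepsilon>0$.

*Constancy.* Suppose that $g_im_i$ is not constant. As $p$ varies, it gives infinitely many lines of $\bigcup_p\mathcal R_p$ in the plane $\Pi_i=\operatorname{span}(m_i,e)$.

Each $s_{\sigma v}$, $\sigma\in W$, preserves every $\mathcal R_p$. So it maps two of these lines into a single plane $\Pi_j$, and hence maps $\Pi_i$ onto $\Pi_j$. Since $e\in\Pi_j$,
$$s_{\sigma v}e=e-\frac{2\varepsilon}{\langle v,v\rangle}\,\sigma v\in\Pi_i .$$
Thus $\sigma\mu\in\mathbb Rm_i$ for all $\sigma$, contradicting $r\ge2$. So all weights are constant, on all of $L$ by continuity.

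*The orbit.* The tube $\mathcal T$ is now isoparametric of codimension $r+1\ge3$. Its curvature normals span the normal space and do not split into two orthogonal families, so it is full and irreducible. By (F4), its focal manifold $L$ is locally an open part of an orbit. The fibre $\Phi H_0$ of the tube is a principal orbit of the slice representation. This fibre is full and irreducible in $V$, so the slice representation is irreducible. ∎

### The direct statement

Take any nonempty open subset of $\{R^\perp\ne0\}$. It suffices to find a smaller one that is an open part of an orbit bundle.

We shrink it repeatedly, so that all the bundles and eigenvalues below are smooth with constant rank and multiplicity. We also arrange that two of the normals $w$ in (3) agree either everywhere or nowhere, and that each $\mu_i$ vanishes either everywhere or nowhere. The blocks themselves are smooth wherever the algebra generated by the shape operators, and its space of symmetric central elements, have constant dimension.

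Since $R^\perp\ne0$, some block $B$ has data $(\mu,w)$ in (3) with $\mu\neq0$.

**A conformal normalization.** Put $\rho=1/|\mu|$. By (4), $\mu_0=\rho\mu$ is constant. In $\mathbb L^{N+2}$ define
$$f_0(p)=(1,p),\qquad f=f_0/\rho,\qquad \tilde\xi=\xi+\langle w,\xi\rangle f_0\quad(\xi\in\nu).$$
Then $f$ is a spacelike immersion, and $\tilde\xi$ is orthogonal to $f$ and $df$. The second equation in (4) gives
$$d\tilde\xi=-df\circ\tilde A_\xi+\widetilde{\nabla^\perp\xi},\qquad \tilde A_\xi=\rho\,(A_\xi-\langle w,\xi\rangle).$$

So the $\tilde\xi$ form a parallel subbundle $\tilde\nu\cong\nu$ of the normal bundle of $f$. Its complement is a Lorentzian plane bundle containing the parallel null field $f$. The null field $f'$ in this plane with $\langle f,f'\rangle=-1$ is then parallel too.

The shape operator $S$ of $f'$ commutes with all the $\tilde A_\xi$. Statements (C1) and (C2) hold for the joint weights of $(\tilde A_{uH},S)$ in $\mathfrak a\oplus\mathbb R$, using the metric induced by $f$.

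The operator $S$ preserves $B$. Let $\phi$ be an eigenvalue of $S|_B$. Its eigenspace is a submodule of $B$, so every $(\sigma\mu_0,\phi)$ is a joint weight. Given a weight vector $Y$ of weight $(\lambda_j,\phi_j)$, choose $\sigma$ with $\sigma\mu_0\ne\lambda_j$. By (C1), $(0,Y\phi)$ is a multiple of $(\sigma\mu_0-\lambda_j,\phi-\phi_j)$. Hence $\phi$ is constant.

Therefore $\mathbf n=f'+\phi f$ is a parallel normal field. Its shape operator is $S-\phi$, and $\langle\mathbf n,f\rangle=-1$. Put $\varepsilon=-\langle\mathbf n,\mathbf n\rangle$.

**The foliation.** Let $D$ be the intersection of $\ker(S-\phi)$ with the sum of all blocks whose normal in (3) is $w$. It is invariant under all shape operators.

The joint weights on $D$ are the $(\rho\mu_i,\phi)$. They are constant on the fibres of $P$, and by (4) each $\rho\mu_i$ has a fixed direction or is zero.

A joint weight on $D^\perp$ either has last coordinate different from $\phi$, or belongs to a block with normal different from $w$. In the second case Lemma 2 shows that it stays in no line on any open subset of a fibre. In both cases it generically lies neither on a line through two weights of $D$ nor in a set $\mathbb R\mu_i\times\{\phi\}$.

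Now (C1) and (C2) show that **$D$ is autoparallel**. Hence the Lorentzian subspace $\mathcal W=df(D^\perp)^\perp$ is constant along each leaf $L$ of $D$. The vector $\mathbf n\in\mathcal W$ is also constant along $L$. So $f(L)$ is a submanifold of
$$\{y\in\mathcal W:\langle y,y\rangle=0,\ \langle y,\mathbf n\rangle=-1\},$$
a space form of curvature $\varepsilon$. Its normal bundle is $\tilde\nu$, and its weights are the $\rho\mu_i$.

Hypothesis 1 of Lemma 6 holds. For hypothesis 2, compare (4) for $\mu$ and for a nonzero $\mu_i$ with the same $w$. With $\theta_i=d\log|\mu_i|$, the form $\theta_i-\theta$ vanishes on the image of every $\tilde A_\xi$, and hence on $E_{\mu_0}$. Since $d(\rho\mu_i)=(\theta_i-\theta)\rho\mu_i$, hypothesis 2 holds.

Lemma 6 now gives $\varepsilon>0$. Write $f=\mathbf n/\varepsilon+y$, with $y$ in the Euclidean space $\mathcal U=\mathcal W\cap\mathbf n^\perp$. On each leaf $b$, the map $y$ parametrizes an open part of an orbit $O_b\subset\mathcal U_b$ of the required kind.

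**Assembling the leaves.** The spaces $\mathcal U_b$ form a vector bundle over a contractible local leaf space $\Sigma$, with the connection induced from $\mathbb L^{N+2}$. We have $\dim\Sigma=N+1-\operatorname{rank}\mathcal U$.

Along curves tangent to $D^\perp$, both $df$ and $d\mathbf n$ lie in $\mathcal W^\perp$, so $y$ is parallel in $\mathcal U$. Thus parallel transport along a short curve from $b$ to $b'$ maps an open part of $O_b$ into $O_{b'}$. By analyticity it maps $O_b$ onto $O_{b'}$.

The holonomy group of $\mathcal U$ at a base point $b_0$ therefore preserves $O=\sqrt\varepsilon\,O_{b_0}$. By (F2) it lies in the group $K$ of the s-representation on $U=\mathcal U_{b_0}$.

Let $\iota|_U$ be a local section of the holonomy bundle of $\mathcal U$, and set $\iota e_0=\mathbf n/\sqrt\varepsilon$. Then $\iota^*d\iota$ takes values in $\mathfrak k$, and $\sqrt\varepsilon f=\iota(e_0+x)$ with $x\in O$. This exhibits the open set as an open part of an orbit bundle.

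### The converse

For any light-cone lift $f$, the normal bundle with its connection is identified with $\operatorname{span}(f,df)^\perp/\mathbb Rf$. Take $f=\iota(e_0+x)$, and put $\vartheta=\iota^*d\iota$.

For $\xi\in\nu_xO$ we have $\langle df,\iota\xi\rangle=\langle dx+\vartheta x,\xi\rangle=0$. Counting dimensions, the normal space is $\iota(\nu_xO)$. The normal connection is the normal part of $d+\vartheta$.

Use frames $k|_{\nu_{x_0}O}$, where $k\in K$ and $x=kx_0$. The connection form is the compression to $\nu_{x_0}O$ of $k^{-1}dk+k^{-1}\vartheta k\in\mathfrak k$. Since $\mathfrak k_{x_0}^\perp$ maps $\nu_{x_0}O$ into $T_{x_0}O$, this form takes values in the slice algebra. So the normal holonomy is contained in the connected slice representation.

Restricting to $\{b\}\times O$ gives the reverse inclusion, by (F5) and the analyticity of $O$. The slice representation has cohomogeneity $\operatorname{rank}(K,U)-1\ge2$, so it is not transitive. ∎

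**Remark.** In Theorem A, formula (3) shows that at points where $R^\perp\ne0$, no $A_\xi$ with $\xi\neq0$ is scalar. In codimension $\frac12n(n+1)-1$, the shape operators therefore act irreducibly on the tangent space, so $D=TM$. Near the generic points of Theorem A, $M$ is then a Möbius image of $O$, and $O$ is a Veronese submanifold by [OR1]. This gives a local form of the Veronese characterization of [OR1] that needs neither homogeneity nor minimality.

## References

[BCO] J. Berndt, S. Console, C. Olmos, *Submanifolds and Holonomy*, 2nd ed., CRC Press, 2016.

[Bo] N. Bourbaki, *Groupes et algèbres de Lie*, Ch. IV–VI, Hermann, 1968.

[CD] S. Console, A. J. Di Scala, *Parallel submanifolds of complex projective space and their normal holonomy*, arXiv:math/0611421.

[CDO] S. Console, A. J. Di Scala, C. Olmos, *A Berger type normal holonomy theorem for complex submanifolds*, Math. Ann. 351 (2011), 187–214.

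[CLO] S. Castañeda-Montoya, G. Lobos, C. Olmos, *Submanifolds of higher rank with curvature normals of constant length*, arXiv:2609.35007.

[DO] A. J. Di Scala, C. Olmos, *Submanifolds with curvature normals of constant length and the Gauss map*, J. Reine Angew. Math. 574 (2004), 79–102.

[DV] A. J. Di Scala, F. Vittone, *Mok's characteristic varieties and the normal holonomy group*, Adv. Math. 308 (2017), 987–1008.

[HO] E. Heintze, C. Olmos, *Normal holonomy groups and s-representations*, Indiana Univ. Math. J. 41 (1992), 869–874.

[HOT] E. Heintze, C. Olmos, G. Thorbergsson, *Submanifolds with constant principal curvatures and normal holonomy groups*, Internat. J. Math. 2 (1991), 167–175.

[O1] C. Olmos, *The normal holonomy group*, Proc. Amer. Math. Soc. 110 (1990), 813–818.

[O2] C. Olmos, *Homogeneous submanifolds of higher rank and parallel mean curvature*, J. Differential Geom. 39 (1994), 605–627.

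[OR1] C. Olmos, R. Riaño-Riaño, *Normal holonomy of orbits and Veronese submanifolds*, J. Math. Soc. Japan 67 (2015), 903–942.

[OR2] C. Olmos, R. Riaño-Riaño, *Normal holonomy and rational properties of the shape operator*, arXiv:1702.01328.

[Si] J. Simons, *On the transitivity of holonomy systems*, Ann. of Math. 76 (1962), 213–234.

[Te] C.-L. Terng, *Submanifolds with flat normal bundle*, Math. Ann. 277 (1987), 95–111.

[Th] G. Thorbergsson, *Isoparametric foliations and their buildings*, Ann. of Math. 133 (1991), 429–446.
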